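\documentclass[11pt, letterpaper]{article}
\usepackage{amsmath, amssymb, amsthm, times, fullpage, hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\adeg}{\widetilde{\mathrm{deg}}}
\newcommand{\TRI}{\mathsf{TRI}}
\newcommand{\OR}{\mathsf{OR}}
\newcommand{\AND}{\mathsf{AND}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ber}{\mathrm{Ber}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\E}{\mathbb{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\title{Approximate degree, triangle detection, and concentration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The approximate degree of a Boolean function is the smallest degree of a real polynomial that stays within $1/3$ of it on every input. For the function that detects a triangle in an $n$-vertex graph, the known bounds were $\Omega(n)$, inherited from $\OR$, and $O(n^{5/4})$. A superlinear lower bound was recently proved for quantum algorithms, but it does not apply to polynomials. We prove the following.

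\begin{itemize}
\item Triangle detection has approximate degree $\tilde\Omega(n^{25/24})$, and so does the detection of any fixed non-bipartite subgraph. It follows that two parties need $\tilde\Omega(n^{25/24})$ qubits of communication to decide whether their graphs have a common triangle, even with prior entanglement. It also follows that triangle detection reconstructs a secret that is perfectly hidden from any $\tilde\Omega(n^{25/24})$ entries of the adjacency matrix.

\item Two general results underlie the proof. The first says that a bounded polynomial of degree $T$, evaluated on a randomly relabeled tripartite graph of maximum degree $\Delta$, is close to a sum of terms that each see only $\tilde O(T\sqrt{\Delta/n})$ vertices. The second extends the link between approximate degree and Binomial concentration found by Bogdanov, Mande, Thaler, and Williamson. For the purpose of approximating $\OR$, an arbitrary function of a prescribed block of $\beta$ bits is worth only about $\sqrt\beta$ in degree, however the blocks overlap.
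\end{itemize}
\end{abstract}

\section{Introduction}

A real polynomial $p$ approximates $f\colon\{0,1\}^M\to\{0,1\}$ if $|p(x)-f(x)|\le 1/3$ for all $x$. The smallest degree of such a polynomial is the approximate degree $\adeg(f)$. Up to constant factors, it bounds from below both the quantum query complexity of $f$ \cite{BBC} and the quantum communication complexity of an associated two-party problem \cite{She11}.

Lower bounds on approximate degree also have a cryptographic meaning. By linear programming duality, if $\adeg(f)>k$ then there are two input distributions that agree on every $k$ coordinates and that $f$ tells apart with advantage $2/3$. Such a pair shares a one-bit secret, with $f$ as the reconstruction function \cite{BIVW,BMTW}.

\medskip\noindent\textbf{Motivation for studying triangle detection.}
Let $\TRI_n$ take the $\binom n2$ adjacency bits of a graph and report whether the graph contains a triangle. This function has been a test case for quantum query techniques for over twenty years, and it is among the targets that Bun, Kothari, and Thaler proposed for the polynomial method \cite{BKT}. It contains $\OR$ on $\Omega(n^2)$ bits as a subfunction, so $\adeg(\TRI_n)=\Omega(n)$ \cite{NS}. Quantum algorithms give $\adeg(\TRI_n)=O(n^{5/4})$ \cite{LG,CLM}.

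Cornelissen, Gilani, and Zhou \cite{CGZ} recently showed that quantum algorithms need $\Omega(n^{13/12})$ queries. Their result does not bound approximate degree, which can be polynomially smaller than quantum query complexity even for functions in $\mathsf{AC}^0$ \cite{BKT}. To our knowledge, $\Omega(n)$ has remained the best lower bound for polynomials.

\medskip\noindent\textbf{Summary of results.}
We prove a lower bound that is superlinear by a polynomial factor (Section~\ref{s:intro-main}). The proof reduces $\OR$ to triangle detection through an intermediate class of functions that is richer than low-degree polynomials. It rests on two statements that do not mention triangles (Section~\ref{s:intro-tools}).

\subsection{A Superlinear Lower Bound for Triangle Detection}
\label{s:intro-main}

Throughout, $\log$ is the binary logarithm, and $\tilde O$ and $\tilde\Omega$ suppress powers of $\log n$.

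\begin{theorem}
\label{thm:main}
$\adeg(\TRI_n)=\Omega\bigl(n^{25/24}/\log^{9/2}n\bigr)$.
\end{theorem}

In particular, a monotone DNF of width three on $M$ variables can have approximate degree $\tilde\Omega(M^{25/48})$. Three further consequences follow.

\begin{corollary}
\label{cor:subgraph}
For every fixed non-bipartite graph $H$, deciding whether an $n$-vertex graph contains $H$ as a subgraph has approximate degree $\tilde\Omega(n^{25/24})$.
\end{corollary}

\begin{corollary}
\label{cor:comm}
Suppose that Alice and Bob hold graphs on the same $n$ vertices. Deciding with bounded error whether some triangle belongs to both graphs requires $\tilde\Omega(n^{25/24})$ qubits of communication, even with unlimited prior entanglement.
\end{corollary}

\begin{corollary}
\label{cor:sharing}
For some $k=\tilde\Omega(n^{25/24})$ there are distributions $\mu$ and $\nu$ on $n$-vertex graphs that agree on every $k$ adjacency bits and satisfy $\E_\mu[\TRI_n]-\E_\nu[\TRI_n]\ge 2/3$.
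\end{corollary}

\noindent\textbf{Discussion.}
Corollaries~\ref{cor:comm} and~\ref{cor:sharing} use the fact that Theorem~\ref{thm:main} is about polynomials. We do not know how to derive either from a quantum query lower bound. For quantum query complexity itself, the bound of \cite{CGZ} is stronger than the one implied here. We do not reach their exponent $13/12$ for polynomials, and the true order of $\adeg(\TRI_n)$ remains open.

\subsection{Two Structural Results on Bounded Polynomials}
\label{s:intro-tools}

\noindent\textbf{Sums of juntas.}
Let $\cA$ be a family of subsets of $[M]$. We call $g\colon\{0,1\}^M\to\R$ an \emph{$\cA$-sum} if it is a sum of functions that each depend only on the coordinates in some $A\in\cA$. Write $z\sim\Ber(\theta)$ when the bits of $z$ are independent with mean $\theta$.

\begin{theorem}
\label{thm:junta}
Suppose that with probability at least $1-\delta$, a uniformly random $S\subseteq[M]$ satisfies
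\begin{equation}
\label{eq:balanced}
\bigl||S\cap A|-|A|/2\bigr|\le D\qquad\text{for all }A\in\cA .
\end{equation}
Then for every $\cA$-sum $g\colon\{0,1\}^M\to[-1,1]$ and every $\theta\in[0,1]$,
\[
\bigl|\E_{z\sim\Ber(\theta)}[g(z)]-g(0)\bigr|\le 2\pi D\sqrt\theta+4\sqrt\delta .
\]
\end{theorem}

If $\cA$ consists of all sets of size $k$, then $D=k/2$, and we recover $\adeg(\OR_M)=\Omega(\sqrt M)$. If instead each member of $\cA$ is a union of $u$ blocks, chosen from a list of $n$ blocks of size $\beta$, then $D=O(u\sqrt{\beta\log n})$ suffices. Here an $\cA$-sum can have degree as large as $u\beta$.

\medskip\noindent\textbf{From edges to vertices.}
Let $V$ be the disjoint union of three sets $X,Y,Z$ of size $n$. A \emph{tripartite graph} is a graph on $V$ with no edge inside a part. For $W\subseteq V$, let $G[W]$ be the graph on $V$ that retains only the edges of $G$ inside $W$. Given a polynomial $p$ in the $3n^2$ edge variables, define
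\begin{equation}
\label{eq:PW}
P(G)=\E_\pi[p(\pi G)],\qquad P_W(G)=\sum_{W'\subseteq W}(-1)^{|W\setminus W'|}P(G[W']),
\end{equation}
where $\pi$ permutes the three parts uniformly and independently. The term $P_W(G)$ depends only on $G[W]$, and $P=\sum_{W\subseteq V}P_W$.

\begin{theorem}
\label{thm:vertex}
There is a constant $C$ such that the following holds whenever $1\le\Delta\le n/C$. Let $p$ have degree at most $T$, and suppose that $|p|\le1$ on all tripartite graphs. Then there is a family $\cW$ of subsets of $V$, each of size at most $C(1+T\sqrt{\Delta/n})\log^3n$, such that
\[
\Bigl|P(G)-\sum_{W\in\cW}P_W(G)\Bigr|\le\frac1{100}
\]
for every tripartite graph $G$ of maximum degree at most $\Delta$.
\end{theorem}

The factor $\sqrt{\Delta/n}$ is the rate at which Grover search finds new neighbors of a vertex. The theorem says that bounded polynomials cannot discover vertices much faster.

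\subsection{Related Works}

\noindent\textbf{Prior Work.}
The upper bound for triangle detection comes from a series of quantum algorithms that includes \cite{MSS,LG,CLM}. Gilani and Zhou \cite{GZ} gave the first superlinear quantum query lower bounds for fixed subgraphs, including all cliques on at least four vertices. Cornelissen, Gilani, and Zhou \cite{CGZ} then treated the triangle and deduced the same bound for every connected non-bipartite graph. Corollary~\ref{cor:subgraph} is the analogue of that deduction for polynomials. Both papers use compressed oracles and follow an algorithm one query at a time, and our proof does not use their arguments. Sherstov \cite{She22} obtained approximate degree $M^{1-\varepsilon}$ for DNFs whose constant width depends on $\varepsilon$.

\medskip\noindent\textbf{Other Related Work.}
Theorem~\ref{thm:junta} builds on the dual polynomial for $\AND$ of Bogdanov, Mande, Thaler, and Williamson \cite{BMTW}. They square the average of the characters $\chi_S$ over all sets $S$ below a size threshold. We square a phased sum over the sets that satisfy \eqref{eq:balanced}. Squared amplitudes whose moments have bounded frequency also appear in the composition theorem of Pednekar and Podder \cite{PP}.

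Clustering an input so that its moments are polynomials in the clustering parameter is an idea from the collision lower bounds of Aaronson and Shi \cite{AS} and Zhandry \cite{Zha}. The vertices of high degree that we must remove are a local counterpart of the inputs of high Hamming weight in \cite{BKT}, although we remove them by a different method.

\subsection{Techniques and Organization}

Theorem~\ref{thm:junta} is proved in Section~\ref{s:junta}. Discarding the unbalanced sets from the Fourier expansion of $\sqrt{\Ber(\theta)}$ barely changes the distribution. It also turns the expectation of $g$ into a trigonometric polynomial of degree at most $2D$, to which Bernstein's inequality applies.

Theorem~\ref{thm:main} is proved in Section~\ref{s:main}. We fix about $n\Delta$ overlapping vertex sets, called slots, of size about $\sigma$. Each slot is controlled by about $\sigma$ hidden bits. If these bits are all zero, the slot contributes at most one edge. If one of them is set, the slot may contribute a triangle. If more are set, it contributes a larger cluster, but with a smaller probability, chosen so that the probability of each edge never changes.

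With this choice, the probability that $w\ge2$ given vertices of a slot are all present is a polynomial of degree $w-2$ in the hidden bits. Theorem~\ref{thm:vertex} then suggests that $\OR$ on $n\Delta\sigma$ bits has approximate degree $\tilde O(T\sqrt{\Delta/n})$. That would give $T=\tilde\Omega(n\sqrt\sigma)$.

The difficulty is that a few large clusters can push the degree of a vertex above $\Delta$, and then Theorem~\ref{thm:vertex} does not apply. This event is rare, but the expansion in Theorem~\ref{thm:vertex} has exponentially many terms, so it cannot be ignored. We delete the offending vertices. The deletion depends on all the hidden bits around a vertex, which ruins the degree bound. However, those bits form a prescribed block, and Theorem~\ref{thm:junta} charges only the square root of its size. The costs balance at $\Delta\approx\sigma^4$, and suitable slots exist for $\sigma\approx n^{1/12}$.

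Section~\ref{s:vertex} proves Theorem~\ref{thm:vertex}, and Section~\ref{s:cor} proves the corollaries. The classical inequalities that we use are stated in Appendix~\ref{s:app}.

\section{A Concentration Bound for Sums of Juntas}
\label{s:junta}

\noindent\textbf{Notation and Definitions.}
For $S\subseteq[M]$, let $\chi_S(z)=(-1)^{\sum_{i\in S}z_i}$ and $\hat g(S)=2^{-M}\sum_zg(z)\chi_S(z)$. Let $\cH$ be the family of sets that satisfy \eqref{eq:balanced}. For real $t$, define
\[
\psi_t=2^{-M}\sum_{S\subseteq[M]}e^{it|S|}\chi_S,\qquad
\psi_t^{\cH}=2^{-M}\sum_{S\in\cH}e^{it|S|}\chi_S .
\]

\begin{proof}[Proof of Theorem~\ref{thm:junta}]
The first sum factors as $\psi_t(z)=\prod_{j}\frac12(1+(-1)^{z_j}e^{it})$. Hence $|\psi_t|^2$ is the distribution $\Ber(\sin^2(t/2))$. Orthogonality of the characters gives
\[
\sum_z|\psi_t^{\cH}(z)|^2\le1,\qquad\sum_z|\psi_t(z)-\psi_t^{\cH}(z)|^2\le\delta .
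\]
By Cauchy--Schwarz, $\sum_z\bigl||\psi_t(z)|^2-|\psi^{\cH}_t(z)|^2\bigr|\le2\sqrt\delta$. Therefore the function
\[
F(t)=\sum_zg(z)\,|\psi_t^{\cH}(z)|^2=2^{-M}\sum_{S,S'\in\cH}\hat g(S\triangle S')\,e^{it(|S|-|S'|)}
\]
satisfies $|F|\le1$ and is within $2\sqrt\delta$ of the expectation of $g$ under $\Ber(\sin^2(t/2))$.

If $\hat g(S\triangle S')\ne0$, then $S\triangle S'\subseteq A$ for some $A\in\cA$. In that case $|S|-|S'|=|S\cap A|-|S'\cap A|$, which is at most $2D$ in absolute value by \eqref{eq:balanced}. So $F$ is a trigonometric polynomial of degree at most $2D$, and Fact~\ref{fact:bernstein} gives $|F(t)-F(0)|\le2D|t|$. To finish, take $t=2\arcsin\sqrt\theta\le\pi\sqrt\theta$.
\end{proof}

\section{The Approximate Degree of Triangle Detection}
\label{s:main}

It suffices to prove Theorem~\ref{thm:main} for tripartite graphs on $V=X\cup Y\cup Z$. We assume that $n$ is sufficiently large, and we set
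\[
\sigma=\lfloor n^{1/12}/2\rfloor,\qquad r=3\sigma,\qquad N=n\sigma^4,\qquad\Delta=9\sigma^4,\qquad\gamma=3\log n .
\]
We write $a_+=\max(a,0)$ and $(a)_k=a(a-1)\cdots(a-k+1)$. All the hard inputs are obtained by relabeling subgraphs of one fixed graph $\Gamma$.

\begin{claim}
\label{claim:host}
There are a tripartite graph $\Gamma$ and sets $C_1,\dots,C_N\subseteq V$, called slots, each with $\sigma$ vertices in every part, such that the following hold.
\begin{enumerate}
\item[(a)] Every vertex lies in at most $2\sigma^5$ slots.
\item[(b)] Every $W\subseteq V$ with $|W|\le\sqrt{n\sigma^5}$ satisfies $\sum_j(|C_j\cap W|-2)_+\le\gamma|W|$.
\item[(c)] Every edge of $\Gamma$ lies in exactly one slot, every triangle of $\Gamma$ lies in a slot, and $\Gamma$ has at least $N\sigma^3/2$ triangles.
\end{enumerate}
\end{claim}

\paragraph*{The encoding.}
Let $M=N(r-2)$, and write a hidden input $z\in\{0,1\}^M$ as $(z_1,\dots,z_N)$ with $z_j\in\{0,1\}^{r-2}$. Given $z$, sample sets $\xi_j\subseteq C_j$ independently as follows. Let $k=|z_j|+2$, where $|z_j|$ is the Hamming weight. With probability $1/\binom k2$, let $\xi_j$ be a uniformly random $k$-subset of $C_j$. Otherwise let $\xi_j$ be empty. The resulting graph is
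\[
G=\Gamma[\xi_1]\cup\dots\cup\Gamma[\xi_N].
\]

\begin{fact}
\label{fact:moments}
If $W\subseteq C_j$ has size $w\ge2$, then $\Pr[W\subseteq\xi_j]=2\,(|z_j|)_{w-2}/(r)_w$. This is a polynomial of degree at most $w-2$ in $z_j$.
\end{fact}

\begin{proof}
The probability is $\frac{2}{k(k-1)}\cdot\frac{(k)_w}{(r)_w}$, and $(k)_w=k(k-1)\,(k-2)_{w-2}$.
\end{proof}

Call a vertex \emph{heavy} if its degree in $G$ exceeds $\Delta$. For $U\subseteq V$, let $h_U$ indicate that every vertex of $U$ is heavy. Let $G^\circ$ be obtained from $G$ by deleting all edges at heavy vertices, so that $G^\circ$ has maximum degree at most $\Delta$.

\begin{claim}
\label{claim:heavy}
For every $z$ and every $U\subseteq V$ with $|U|\le\sqrt{n\sigma^5}$, we have $\E[h_U]\le2^{-\sigma^3|U|}$.
\end{claim}

\begin{claim}
\label{claim:gap}
If $z=0$, then $G^\circ$ is triangle-free. If $z\sim\Ber(\theta)$ with $\theta=135/(n\sigma^5)$, then $G^\circ$ contains a triangle with probability at least $0.99$.
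\end{claim}

Now let $p$ be a polynomial of degree $T$ that approximates triangle detection, so that $|p|\le4/3$. Define $P$ and $P_W$ by \eqref{eq:PW}, and let
\[
f(z)=\E[P(G^\circ)],
\]
where the expectation is over $\xi_1,\dots,\xi_N$. For $U\subseteq V$, let $B(U)\subseteq[M]$ consist of the hidden bits of all slots that meet $U$. By Claim~\ref{claim:host}(a), $|B(U)|\le6\sigma^6|U|$.

The next lemma is the heart of the reduction. In its statement, $C$ is the constant of Theorem~\ref{thm:vertex}.

\begin{lemma}
\label{lemma:sum}
Let $m$ be an integer with $C(1+T\sqrt{\Delta/n})\log^3n\le m\le\sqrt{n\sigma^5}$. Put $u=\lceil2m\log n/\sigma^3\rceil$ and
\[
\cA=\{B(U)\cup I\ :\ U\subseteq V,\ |U|<u,\ I\subseteq[M],\ |I|\le\gamma m\}.
\]
Then there is an $\cA$-sum $g$ with $|f(z)-g(z)|\le0.03$ for all $z$.
\end{lemma}

We first derive the theorem. The three claims and the lemma are proved in Sections~\ref{s:host}--\ref{s:sum}.

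\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m=\lfloor10^{-4}\sqrt{n\sigma^5}/\log^{3/2}n\rfloor$. Suppose that $T\le c\,n\sqrt\sigma/\log^{9/2}n$ for a sufficiently small constant $c>0$. Since $\sqrt{\Delta/n}=3\sigma^2/\sqrt n$, Lemma~\ref{lemma:sum} applies. It gives an $\cA$-sum $g$, and $|g|\le2$.

Relabeling a graph does not affect whether it has a triangle. So Claim~\ref{claim:gap} gives $f(0)\le1/3$ and $\E_{z\sim\Ber(\theta)}[f(z)]\ge0.99\cdot\frac23-0.01\cdot\frac13>0.65$. Hence
\begin{equation}
\label{eq:gap}
\E_{z\sim\Ber(\theta)}[g(z)]-g(0)\ge\tfrac14 .
\end{equation}

Next we verify \eqref{eq:balanced}. Let $D_0=3\sigma^3u\sqrt{\ln n}$. For a fixed $U$ with $|U|<u$, Hoeffding's inequality gives
\[
\Pr_S\Bigl[\bigl||S\cap B(U)|-|B(U)|/2\bigr|>D_0\Bigr]\le2\exp\Bigl(-\frac{2D_0^2}{6\sigma^6u}\Bigr)=2n^{-3u}.
\]
There are at most $(3n+1)^u$ such sets $U$. Adding the coordinates of $I$ changes the deviation by at most $|I|/2$. So \eqref{eq:balanced} holds with $D=D_0+\gamma m/2$ and $\delta=o(1)$.

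Since $m\ge\sigma^3$, we have $\sigma^3u\le3m\log n$. Therefore
\[
D\le11\,m\log^{3/2}n\le11\cdot10^{-4}\sqrt{n\sigma^5}.
\]
By Theorem~\ref{thm:junta} applied to $g/2$, the left side of \eqref{eq:gap} is at most
\[
4\pi D\sqrt\theta+o(1)\le4\pi\cdot11\cdot10^{-4}\sqrt{135}+o(1)<\tfrac15 .
\]
This is a contradiction. Thus $T=\Omega(n\sqrt\sigma/\log^{9/2}n)=\Omega(n^{25/24}/\log^{9/2}n)$.
\end{proof}

\subsection{Proof of Claim~\ref{claim:host}}
\label{s:host}

Choose the slots independently, each by taking a uniformly random $\sigma$-subset of every part. We show that the three properties hold simultaneously with positive probability. Note that $\sigma^{12}/n\le2^{-12}$.

\paragraph*{Property (a).}
The number of slots that contain a given vertex is Binomial with mean $\sigma^5$. By Fact~\ref{fact:chernoff} and a union bound, (a) fails with probability at most $3n\,e^{-\sigma^5/3}=o(1)$.

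\paragraph*{Property (b).}
Fix $W$ of size $w$ with $1\le w\le\sqrt{n\sigma^5}$, and let $\mu=\sigma w/n\le1$. A given set of $k$ vertices lies in $C_j$ with probability at most $(\sigma/n)^k$. So $\Pr[|C_j\cap W|\ge k]\le\mu^k/k!$, and
\[
\E\bigl[e^{(|C_j\cap W|-2)_+}\bigr]\le1+\sum_{k\ge3}\frac{e^{k-2}\mu^k}{k!}\le1+2\mu^3 .
\]
Moreover, $N\mu^3=\sigma^7w^3/n^2\le w\sigma^{12}/n\le w$. By independence and Markov's inequality, $W$ violates (b) with probability at most $e^{(2-\gamma)w}\le(e^2/n^3)^w$. Summing over the at most $(3n)^w$ sets of each size $w$ gives $o(1)$.

\paragraph*{Property (c).}
Let $v,v'\in C_j$ lie in different parts. Say that the pair $vv'$ is \emph{blocked in $j$} if one of the following holds:
\begin{itemize}
\item it lies in another slot; or
\item there are a vertex $v''$ of the third part and distinct indices $j',j''\ne j$ with $v,v''\in C_{j'}$ and $v',v''\in C_{j''}$.
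\end{itemize}
Let $\Gamma$ consist of the pairs from different parts that lie in some slot and are not blocked in it. Every edge of $\Gamma$ then lies in exactly one slot. The three edges of a triangle of $\Gamma$ cannot lie in three distinct slots, because they would be blocked. So two of them lie in the same slot, and that slot contains the triangle.

Conditioned on $C_j$, a given pair is blocked in $j$ with probability at most
\[
\frac{N\sigma^2}{n^2}+n\Bigl(\frac{N\sigma^2}{n^2}\Bigr)^2=\frac{\sigma^6+\sigma^{12}}n\le2^{-11}.
\]
There are $N\sigma^3$ ways to choose a slot and one of its vertices from each part. Each choice with no blocked pair gives a different triangle of $\Gamma$. By Markov's inequality, the probability that more than half of the choices have a blocked pair is at most $6\cdot2^{-11}$. \qed

\subsection{Proofs of Claim~\ref{claim:heavy} and Claim~\ref{claim:gap}}

\begin{proof}[Proof of Claim~\ref{claim:heavy}]
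The degrees in $G$ of the vertices of $U$ sum to at most $\sum_j|\xi_j\cap U|\,(|\xi_j|-1)$. Define
\[
L_j=\min(|\xi_j\cap U|,2)\cdot(|\xi_j|-1).
\]
By Claim~\ref{claim:host}(b), the sum of the degrees is at most
\[
\sum_jL_j+r\sum_j(|C_j\cap U|-2)_+\le\sum_jL_j+r\gamma|U|\le\sum_jL_j+\sigma^4|U| .
\]
So $h_U=1$ implies $\sum_jL_j\ge8\sigma^4|U|$.

The variables $L_j$ are independent and take values in $[0,6\sigma]$. For $v\in C_j$, Fact~\ref{fact:moments} gives
\[
\E\bigl[\one[v\in\xi_j]\,(|\xi_j|-1)\bigr]=\sum_{v'\in C_j\setminus\{v\}}\Pr[v,v'\in\xi_j]=\frac2r ,
\]
whatever the value of $z$. Hence $\sum_j\E[L_j]\le|U|\cdot2\sigma^5\cdot2/r=\frac43\sigma^4|U|$. By Fact~\ref{fact:chernoff}, applied to the variables $L_j/(6\sigma)$, we conclude that $\E[h_U]\le2^{-8\sigma^4|U|/(6\sigma)}\le2^{-\sigma^3|U|}$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:gap}]
By Claim~\ref{claim:host}(c), all three edges of a triangle of $G$ come from a single graph $\Gamma[\xi_j]$. When $z=0$, every $\xi_j$ has two vertices, so $G$ and $G^\circ$ are triangle-free.

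Now let $z\sim\Ber(\theta)$, and let $t_j$ be the number of triangles of $\Gamma$ in $C_j$. We have $|z_j|=1$ with probability $(r-2)\theta(1-\theta)^{r-3}\ge\sigma\theta$. In that case, with probability $1/3$, the set $\xi_j$ is uniform among the $\binom r3\le\frac92\sigma^3$ triples of $C_j$. So $\xi_j$ is a triangle of $\Gamma$ with probability at least $2\theta t_j/(27\sigma^2)$.

These events are independent, and their probabilities sum to at least $\theta N\sigma/27=5$. Therefore $G$ has a triangle except with probability $e^{-5}<0.007$. By Claim~\ref{claim:heavy}, $G^\circ=G$ except with probability $3n\,2^{-\sigma^3}=o(1)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lemma:sum}}
\label{s:sum}

\paragraph*{Proof outline.}
We expand $P(G^\circ)$ into terms that see few vertices. We then express the deletion of heavy vertices by inclusion--exclusion, which Claim~\ref{claim:heavy} allows us to truncate. Finally, we average each remaining term using Fact~\ref{fact:moments}.

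\medskip\noindent\textbf{Step 1.}
Apply Theorem~\ref{thm:vertex} to $\frac34p$. This gives a family $\cW$ of sets of size at most $m$ such that, for every outcome of the sampling,
\[
\Bigl|P(G^\circ)-\sum_{W\in\cW}P_W(G^\circ)\Bigr|\le0.02 .
\]
If $W$ contains a heavy vertex $v$, then $v$ is isolated in $G^\circ$. The terms $W'$ and $W'\triangle\{v\}$ in \eqref{eq:PW} then cancel, so $P_W(G^\circ)=0$. If $W$ contains no heavy vertex, then $G^\circ[W]=G[W]$. In both cases,
\[
P_W(G^\circ)=P_W(G)\prod_{v\in W}(1-h_{\{v\}}).
\]

\medskip\noindent\textbf{Step 2.}
Define
\[
g(z)=\sum_{W\in\cW}\ \sum_{U\subseteq W,\ |U|<u}(-1)^{|U|}\,\E[P_W(G)\,h_U].
\]
By Fact~\ref{fact:bonferroni} and Claim~\ref{claim:heavy},
\[
\E\Bigl|\prod_{v\in W}(1-h_{\{v\}})-\sum_{U\subseteq W,\ |U|<u}(-1)^{|U|}h_U\Bigr|\le\sum_{U\subseteq W,\ |U|=u}\E[h_U]\le2^{|W|}\,2^{-\sigma^3u}\le2^{|W|}n^{-2m}.
\]
Also $|P_W|\le2^{|W|+1}$. So for every $z$,
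\[
|f(z)-g(z)|\le0.02+2n^{-2m}\sum_{|W|\le m}4^{|W|}\le0.02+2n^{-2m}(12n+1)^m\le0.03 .
\]

\medskip\noindent\textbf{Step 3.}
It remains to show that each term $\E[P_W(G)h_U]$ is an $\cA$-sum. Let $J$ be the set of indices of the slots that meet $U$. The indicator $h_U$ depends only on $(\xi_j)_{j\in J}$.

For $j\notin J$, the product $P_W(G)h_U$ depends on $\xi_j$ only through the graph $\Gamma[\xi_j\cap W]$. It is therefore a function of $\xi_j\cap W$ that takes the same value on all sets of size at most one. Such functions are spanned by the indicators $\one[W_j\subseteq\xi_j]$ with $W_j\subseteq C_j\cap W$ and $|W_j|\ne1$. Expanding in each $j\notin J$, we write $P_W(G)h_U$ as a sum of products
\[
\varphi\bigl((\xi_j)_{j\in J}\bigr)\prod_{j\notin J}\one[W_j\subseteq\xi_j],\qquad W_j\subseteq C_j\cap W,\quad|W_j|\ne1 .
\]

The sets $\xi_j$ are independent, so the expectation of such a product factors. The expectation of $\varphi$ depends only on the bits in $B(U)$. By Fact~\ref{fact:moments} and Claim~\ref{claim:host}(b), the expectation of the other factors is a polynomial in $z$ of degree at most
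\[
\sum_j(|C_j\cap W|-2)_+\le\gamma m .
\]
Splitting this polynomial into monomials gives an $\cA$-sum. \qed

\section{Proof of Theorem~\ref{thm:vertex}}
\label{s:vertex}

\emph{Proof outline.}
We first truncate the expansion in one part. To bound the contribution of $k$ vertices of $X$, we copy their neighborhoods to many random locations, until the graph becomes dense. The polynomial stays bounded throughout, which limits its Taylor coefficients in the copying rate. We then truncate the three parts in turn.

We may assume that $p$ is multilinear, that $T\ge1$, and that $\Delta\le n/4900$. Put
\[
L=\lceil T\log(8e^4n^2)\rceil,\qquad K_0=70L\sqrt{\Delta/n}.
\]
For a function $F$ on tripartite graphs and $I\subseteq X$, define
\[
\partial_IF(G)=\sum_{I'\subseteq I}(-1)^{|I\setminus I'|}F(G[I'\cup Y\cup Z]).
\]
By M\"obius inversion, $F=\sum_{I\subseteq X}\partial_IF$.

\begin{lemma}
\label{lemma:side}
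If $G$ has maximum degree at most $\Delta$ and $K_0\le k\le n$, then $\bigl|\sum_{I\subseteq X,\,|I|=k}\partial_IP(G)\bigr|\le2\cdot4^{-k}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:vertex}]
Let $\|\cdot\|$ denote the maximum absolute value over tripartite graphs of maximum degree at most $\Delta$. This class of graphs is closed under deleting edges. Let $\cT_X^K=\sum_{I\subseteq X,\,|I|\le K}\partial_I$ and $\lambda=\lceil\log(3n)\rceil$. For every integer $K\ge K_0$ and every $F$,
\[
\|P-\cT_X^KP\|\le4^{-K},\qquad\|\cT_X^KF\|\le(2n+1)^K\|F\|\le2^{\lambda K}\|F\| .
\]
The first bound follows from Lemma~\ref{lemma:side}, and the second from counting terms. The same bounds hold for the operators $\cT_Y^K$ and $\cT_Z^K$, defined analogously.

Take $K_1=\lceil K_0\rceil+4$, $K_2=\lambda K_1$, and $K_3=\lambda K_2$. Telescoping gives
\[
\|P-\cT_X^{K_1}\cT_Y^{K_2}\cT_Z^{K_3}P\|\le4^{-K_1}+2^{K_2}4^{-K_2}+2^{K_2+K_3}4^{-K_3}\le\frac1{100}.
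\]
The function $\cT_X^{K_1}\cT_Y^{K_2}\cT_Z^{K_3}P$ is the sum of $P_W$ over all sets $W$ that have at most $K_1$, $K_2$, and $K_3$ vertices in $X$, $Y$, and $Z$, respectively. These sets have size $O((1+T\sqrt{\Delta/n})\log^3n)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lemma:side}}

It suffices to prove the bound with the permutations of $Y$ and $Z$ fixed. We absorb these permutations into $p$, so that only the permutation of $X$ is random.

For $R\subseteq X\times X$, define a graph $G_R$ as follows. It has the same edges between $Y$ and $Z$ as $G$. A vertex $a\in X$ is adjacent to $v\in Y\cup Z$ if there is a pair $(x,a)\in R$ such that $xv$ is an edge of $G$. Let
\[
q(R)=\sum_{R'\subseteq R}(-1)^{|R\setminus R'|}p(G_{R'}),\qquad\text{so that}\qquad p(G_R)=\sum_{R'\subseteq R}q(R').
\]
Let $\mu_k$ be the sum of $q(R)$ over all \emph{matchings} $R$ of size $k$, that is, sets of $k$ pairs with distinct first coordinates and distinct second coordinates. A random permutation restricts to a uniformly random injection on each $k$-set $I$. Therefore
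\begin{equation}
\label{eq:matchings}
\sum_{|I|=k}\partial_IP(G)=\frac{\mu_k}{(n)_k}.
\end{equation}

Fix $A_1,A_2\subseteq X$. Let $R$ contain each pair of $A_1\times A_2$ independently with probability $\theta$, and write
\[
\Phi(\theta)=\E[p(G_R)]=\sum_{k\ge0}a_k\theta^k,\qquad a_k=\sum_{R'\subseteq A_1\times A_2,\ |R'|=k}q(R').
\]

\begin{claim}
\label{claim:coeff}
For every $k\ge1$, we have $|a_k|\le2\bigl(e^2\Delta\max(1,L^2/k^2)\bigr)^k$.
\end{claim}

\begin{proof}
Expand $p=\sum_{|E|\le T}c_E\prod_{e\in E}(1-x_e)$, where $x_e$ are the edge variables. M\"obius inversion gives $|c_E|\le2^{|E|}$. Hence $\sum_E|c_E|\le(3n^2+1)^T2^T\le(8n^2)^T$.

An edge $av$ with $a\in X$ is absent from $G_R$ exactly when $R$ avoids the at most $\Delta$ pairs $(x,a)$ for which $x$ is a neighbor of $v$. So the expectation of $\prod_{e\in E}(1-x_e)$ is either zero or a power of $1-\theta$ with exponent at most $\Delta T$. It follows that for complex $\theta$ with $|\theta|\le4/\Delta$,
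\[
|\Phi(\theta)|\le(8n^2)^Te^{4T}\le2^L .
\]
Cauchy's estimate gives $|a_k|\le2^L(\Delta/4)^k$, which proves the claim for $k>L$.

The same estimate shows that $\sum_{k>L}|a_k|\theta^k\le1$ for $0\le\theta\le1/\Delta$. On this interval $|\Phi|\le1$, since $\Phi$ is an average of values of $p$. So the polynomial $\sum_{k\le L}a_k\theta^k$ is bounded by $2$ on $[0,1/\Delta]$. Fact~\ref{fact:markov} now proves the claim for $k\le L$.
\end{proof}

To isolate the matchings, choose $A_1$ and $A_2$ independently at random, including each vertex with probability $\eta$ and $\zeta$, respectively. Then
\[
\E[a_k]=\sum_{|R|=k}q(R)\,\eta^{s_1(R)}\zeta^{s_2(R)},
\]
where $s_1(R)$ and $s_2(R)$ count the distinct first and second coordinates in $R$. This polynomial has degree at most $k$ in each of $\eta$ and $\zeta$, and its coefficient of $\eta^k\zeta^k$ is $\mu_k$. On $[0,1]^2$ it obeys the bound of Claim~\ref{claim:coeff}. Applying Fact~\ref{fact:markov} with degree $k$, once in each variable, gives
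\[
|\mu_k|\le2\bigl(e^6\Delta\max(1,L^2/k^2)\bigr)^k .
\]
Finally, $(n)_k\ge(n!)^{k/n}\ge(n/e)^k$. So \eqref{eq:matchings} is at most
\[
2\Bigl(\frac{e^7\Delta}{n}\max(1,L^2/k^2)\Bigr)^k\le2\Bigl(\frac{e^7}{4900}\Bigr)^k\le2\cdot4^{-k}
\]
in absolute value. Here we used $\Delta\le n/4900$ and $k\ge70L\sqrt{\Delta/n}$. \qed

\section{Proofs of Corollaries~\ref{cor:subgraph}, \ref{cor:comm}, and~\ref{cor:sharing}}
\label{s:cor}

The first two proofs are reductions from triangle detection in tripartite graphs, for which Section~\ref{s:main} established the lower bound.

\begin{proof}[Proof of Corollary~\ref{cor:subgraph}]
Among the subgraphs of $H$ to which $H$ has a homomorphism, let $K$ be one with the fewest vertices. Every homomorphism from $K$ to itself is then an automorphism. Since $H$ is not bipartite, $K$ contains a cycle $a_1a_2\cdots a_\ell$.

Given a tripartite graph $G$, build a graph $G'$ with one class of vertices for each vertex of $K$. The classes of $a_1,\dots,a_{\ell-2}$ are copies of $X$, and consecutive copies are joined by the identity matching. The classes of $a_{\ell-1}$ and $a_\ell$ are $Y$ and $Z$. The edges of $G$ are placed along the three remaining edges of the cycle. Every other class is a single vertex, and every other edge of $K$ becomes a complete bipartite graph.

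Let $\kappa\colon G'\to K$ map each vertex to its class. By construction, $G$ has a triangle if and only if there is a homomorphism $s\colon K\to G'$ such that $\kappa\circ s$ is the identity. For any homomorphism $s\colon K\to G'$, the map $\kappa\circ s$ is an automorphism, and we can compose $s$ with its inverse. So $G$ has a triangle if and only if $K$ has a homomorphism to $G'$, or equivalently, $H$ has one.

Now replace each vertex of $G'$ by $|V(H)|$ non-adjacent twins. The resulting graph contains $H$ exactly when $H$ has a homomorphism to $G'$. It has $O(n)$ vertices, and each of its adjacency bits is a constant or a bit of $G$. Padding with isolated vertices does not affect the argument.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:comm}]
We use the following consequence of the pattern matrix method \cite{She11}. For every Boolean function $\phi$, the two-party function that evaluates $\phi$ at the bits $x_e=\bigvee_{i=1}^4(a_{e,i}\wedge b_{e,i})$ has bounded-error quantum communication complexity $\Omega(\adeg(\phi))$, even with prior entanglement. Take $\phi$ to be tripartite triangle detection.

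Replace each vertex by $16$ copies. A copy is labeled by two indices in $[4]$, one for each of the other two parts. Consider copies of vertices $v$ and $v'$ from different parts. Alice joins them if their indices for each other's part have a common value $i$ and $a_{vv',i}=1$. Bob does the same with $b$.

A triangle common to the two graphs projects to a triangle in $x$. Conversely, given a triangle in $x$, choose for each of its edges $e$ an index $i$ with $a_{e,i}=b_{e,i}=1$. These three indices determine copies of the three vertices that form a common triangle. The two graphs have $48n$ vertices.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharing}]
Let $k=\adeg(\TRI_n)-1$. By linear programming duality (see \cite{BIVW}), there is a function $\psi$ that is orthogonal to all polynomials of degree at most $k$ and satisfies $\sum_G|\psi(G)|=1$ and $\sum_G\psi(G)\TRI_n(G)>1/3$. Take $\mu=2\psi_+$ and $\nu=2(-\psi)_+$.
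\end{proof}

\appendix
\section{Classical Inequalities}
\label{s:app}

The inequalities of Bernstein and V.~A. Markov can be found in \cite{BE}.

\begin{fact}[Bernstein]
\label{fact:bernstein}
If $F$ is a trigonometric polynomial of degree at most $d$ and $|F|\le1$ on $\R$, then $|F'|\le d$ on $\R$.
\end{fact}

\begin{fact}[V.~A. Markov]
\label{fact:markov}
If a real polynomial $\sum_{k=0}^La_k\theta^k$ is bounded by $1$ in absolute value on $[0,b]$, then $|a_k|\le\bigl(e^2L^2/(bk^2)\bigr)^k$ for $1\le k\le L$.
\end{fact}

\begin{proof}
Markov's inequality states that a polynomial of degree at most $L$ that is bounded by $1$ on $[-1,1]$ has $k$-th derivative at most $\prod_{i=0}^{k-1}(L^2-i^2)/(2i+1)$ in absolute value on that interval. Rescaling gives $|a_k|\le(4L^2/b)^k/(2k)!$, and $(2k)!\ge(2k/e)^{2k}$.
\end{proof}

\begin{fact}[Chernoff--Hoeffding]
\label{fact:chernoff}
Let $\Sigma$ be a sum of $s$ independent random variables with values in $[0,1]$, and let $\mu=\E[\Sigma]$. Then $\Pr[\Sigma\ge2\mu]\le e^{-\mu/3}$, and $\Pr[\Sigma\ge a]\le2^{-a}$ for every $a\ge6\mu$. Moreover, $\Pr[|\Sigma-\mu|>a]\le2e^{-2a^2/s}$ for every $a>0$.
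\end{fact}

\begin{fact}[Bonferroni]
\label{fact:bonferroni}
For bits $(b_v)_{v\in W}$ and an integer $u\ge1$,
\[
\Bigl|\prod_{v\in W}(1-b_v)-\sum_{U\subseteq W,\ |U|<u}(-1)^{|U|}\prod_{v\in U}b_v\Bigr|\le\sum_{U\subseteq W,\ |U|=u}\ \prod_{v\in U}b_v .
\]
\end{fact}

\begin{proof}
Let $s$ be the number of ones. If $s=0$, both sides vanish. Otherwise the left side equals $\binom{s-1}{u-1}$ and the right side equals $\binom su$.
\end{proof}

\end{document}
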